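\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\sJ}{\mathsf{J}}
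\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\title[Log topological recursion and spectral traces]{Log topological recursion and the spectral traces\\ of quantum mirror curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that logarithmic topological recursion computes, to all orders, the 't~Hooft expansion of the fermionic spectral traces of quantized mirror curves. The result holds for all positive 't~Hooft parameters and for every operator whose monomials lie on two parallel sides of its Newton polygon. This covers local $\mathbb P^2$, local $\mathbb P^1\times\mathbb P^1$, the three-term operators, and mirror curves of arbitrary genus. In these cases it proves the conjecture of Mari\~no and Zakany and its extension to higher genus, with the additive constants fixed by the gap condition.
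\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Logarithmic topological recursion}

Topological recursion~\cite{EO07} produces differentials $\omega^{(g)}_n$ from a compact Riemann surface with two functions $x$ and $y$. On the mirror curve of a toric Calabi--Yau threefold these functions are logarithms of the coordinates. For a generic framing the recursion then computes Gromov--Witten invariants, by the remodeling theorem~\cite{BKMP,EO15,FLZ}.

For special framings $y$ has logarithmic singularities at regular points of $x$, and the recursion has to be corrected. The correction is the \emph{logarithmic topological recursion} (LogTR) of Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin~\cite{ABDKS}, which builds on computations of Hock~\cite{Hock}. It gives $\omega^{(g)}_1$ extra poles at these points. The form of the poles was dictated by compatibility with the $x-y$ swap.

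Both recursions produce formal series. A basic question is whether these series are the asymptotic expansions of functions defined independently of them. For the spectral curve of a matrix model the function is the matrix integral. For a mirror curve the expected answer comes from spectral theory.

\subsection{Spectral traces}

Weyl quantization turns the equation of a mirror curve into an operator on $L^2(\R)$ that depends on $\hbar>0$ and on the moduli $\kappa_v$. Grassi, Hatsuda and Mari\~no~\cite{GHM}, and in higher genus Codesido, Grassi and Mari\~no~\cite{CGM}, proposed its Fredholm determinant as a non-perturbative definition of the topological string. The Taylor coefficients $Z(N,\hbar)$ of the determinant are called \emph{fermionic spectral traces}. The link with the genus expansion is the following conjecture, formulated in detail by Mari\~no and Zakany~\cite{MZ} and extended in~\cite{KMZ,CGM,BGT}:
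\begin{quote}
\emph{As $\hbar\to\infty$ with $N/\hbar$ fixed, the asymptotic expansion of $\log Z(N,\hbar)$ is the genus expansion of the topological string in the conifold frame.}
\end{quote}

We prove this for all operators whose monomials lie on two parallel sides of the Newton polygon (Theorem~\ref{thm:main} and Corollary~\ref{cor:framing}). There is no restriction on the genus of the curve or on the size of the 't~Hooft parameters.

What the traces produce is LogTR. We write $Z(N,\hbar)$ as the partition function of a Coulomb gas in a strip. The particles fill horizontal slits, and the mirror curve is the double of the slit strip. Each factor $1+e^x$ of the operator gives a corner of the boundary potential, smoothed by the logistic distribution. The moments of this distribution give exactly the extra poles postulated in~\cite{ABDKS}. The $x-y$ swap theorem of~\cite{ABDKS} then takes us to a generic framing, where the remodeling theorem applies.

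\subsection{Earlier work}

The kernels of the three-term operators were computed by Kashaev and Mari\~no~\cite{KM}. The resulting matrix integrals were written down in~\cite{MZ,KMZ,CGM,BGT} and compared there with the topological string to finite order. Exact planar solutions in genus one are in~\cite{KMZ,Zak}. The gluing of two slits on a cylinder goes back to Kostov's solution of the six-vertex model~\cite{Kos}. For local $\mathbb P^2$ the closest earlier result is due to Brini~\cite{Bri}. He related the conifold frame potentials to an ensemble of repelling particles on a half-line and deduced the conifold gap. A gap theorem for topological recursion is proved in~\cite{CCFZ}. We are not aware of an earlier all-order result on these traces for curves of higher genus.

Our proof that an expansion exists adapts the method of Borot, Guionnet and Kozlowski~\cite{BG,BGK}, together with the transport maps of~\cite{BFG}. The passage from Dyson--Schwinger equations to a recursion follows Borot, Eynard and Orantin~\cite{BEO}. The curves that we obtain are of Harnack type, and our parameters are the area coordinates of Kenyon and Okounkov~\cite{KO}. Free energies and variational formulas for LogTR are studied in~\cite{HMO}; we prove the one formula of this kind that we need.

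\subsection{Organization of the paper}

Section~\ref{sec:main} defines the traces and the spectral curve and states the main theorem. Section~\ref{sec:appl} derives the comparison with the topological string and gives examples. Section~\ref{sec:gas} constructs the Coulomb gas and the curve. The main theorem is proved in Section~\ref{sec:proof}.

\subsection{Notation}
\begin{itemize}
\item $\Lambda=\hbar/2\pi$, $g_s=4\pi^2/\hbar=2\pi/\Lambda$, and $\epsilon=ig_s$.
\item $\cS(u)=u^{-1}(e^{u/2}-e^{-u/2})$, and $[\epsilon^p]$ extracts a coefficient.
\item A lattice point is written $v=(j,k)$, and $s=\Re u$.
\item $\mu(f)=\int f\,d\mu$. For a kernel $G$ we write $G\mu$ for the potential of $\mu$ and $G(\mu,\mu')$ for the mutual energy.
\item $\mathrm B_{2g}$ are the Bernoulli numbers.
\end{itemize}

\section{Main definitions and main theorem}\label{sec:main}

\subsection{Operators and their traces}

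Let $\Delta$ be the lattice polygon with bottom side $[0,p]\times\{0\}$ and top side $[j_*,j_*+p']\times\{d\}$. One of these sides may be a point. Fix real numbers $\xi_1<\dots<\xi_p$ and $\xi'_1<\dots<\xi'_{p'}$, and put
\[
P_0(x)=\prod_{a=1}^p\bigl(1+e^{x-\Lambda\xi_a}\bigr),\qquad
P_d(x)=e^{j_*x}\prod_{a=1}^{p'}\bigl(1+e^{x-\Lambda\xi'_a}\bigr).
\]
This is the usual 't~Hooft scaling of the masses. With $\hat y=i\hbar\partial_x$, the Weyl quantization of $P_0(x)+P_d(x)e^{dy}$ is
\[
\mathsf O=P_0(x)+e^{d\hat y/2}P_d(x)e^{d\hat y/2}.
\]
Its quadratic form is
\[
\|\psi\|^2=\int_\R\Bigl(P_0(x)|\psi(x)|^2+P_d(x)\,|\psi(x+\tfrac{id\hbar}2)|^2\Bigr)dx .
\]
Let $\cH$ be the Hilbert space of holomorphic functions on $0<\Im x<d\hbar/2$ that have finite norm and for which $e^{-C|x|}\psi$ is bounded in $L^2$ on horizontal lines for some $C$. For an interior lattice point $v=(j,k)$ of $\Delta$, the quantization of $e^{jx+ky}$ has the form $\int e^{jx}|\psi(x+\frac{ik\hbar}2)|^2dx$. Let $A_v$ be the operator on $\cH$ given by this form. We shall see that it is of trace class.

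\begin{definition}
Fix a nonempty set $\cI$ of interior lattice points of $\Delta$. The \emph{fermionic spectral traces} are defined by
\[
\det\nolimits_{\cH}\Bigl(1+\sum_{v\in\cI}\kappa_vA_v\Bigr)=\sum_{N\in\Z_{\ge0}^{\cI}}Z(N,\hbar)\prod_{v\in\cI}\kappa_v^{N_v}.
\]
\end{definition}

This is the determinant of~\cite{GHM,CGM}, written in terms of forms. If $\Delta$ is translated so that $v$ is the origin, then $A_v$ is unitarily equivalent to the inverse $\rho$ of the corresponding operator on $L^2(\R)$. For $\cI=\{v\}$ we thus have $Z(N,\hbar)=\operatorname{Tr}\wedge^N\rho$.

\subsection{The spectral curve}

The Green function of the strip $\Pi=\{0<\Im u<\pi d\}$ is
\[
G(u,u')=\log\left|\frac{\sinh((u-\bar u')/2d)}{\sinh((u-u')/2d)}\right| .
\]
Let $V$ be the Poisson integral in $\Pi$ of the convex boundary values
\[
\sum_a(s-\xi_a)_+\quad\text{at the bottom},\qquad j_*s+\sum_a(s-\xi'_a)_+\quad\text{at the top}.
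\]
Then $V_{ss}$ is a sum of Poisson kernels, so it is positive. On the line $\R+i\pi k$, the limits of $V_s$ at $\pm\infty$ are the ends of the section of $\Delta$ at height $k$. Hence $V-js$ grows linearly in both directions when $(j,k)$ is interior.

For $\nu\in\R_{>0}^{\cI}$ consider positive measures $\mu_v$ on $\R+i\pi k$ of mass $\nu_v/2\pi$. Let $\mu=\sum_v\mu_v$ minimize
\begin{equation}\label{eq:energy}
\cE(\mu)=G(\mu,\mu)+\sum_{v\in\cI}\mu_v(V-js).
\end{equation}
Put
\[
H=V+2G\mu,\qquad y=-2\pi i\,\partial_uH .
\]

\begin{proposition}\label{prop:curve}
The minimizer is unique and has the following properties.
\begin{enumerate}
\item The supports $I_v$ of the $\mu_v$ are disjoint segments. The density of $\mu_v$ is $h_v(s)\sqrt{(s-e_v^-)(e_v^+-s)}$, where $e_v^\pm$ are the endpoints and $h_v$ is analytic and positive on $[e_v^-,e_v^+]$.
\item There are constants $T_v$ such that the function $E_v=H-js-T_v$ on $\R+i\pi k$ is convex, zero on $I_v$, and positive elsewhere.
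\item On $D=\Pi\setminus\bigcup I_v$ the function $y$ is holomorphic and $\Im(dy/du)<0$.
\item Let $\Sigma$ be the Schottky double of $D$, completed by two points at $s=\pm\infty$. Then $X=e^u$ and $Y=e^y$ are meromorphic on $\Sigma$. The form $du$ has simple poles at $s=\pm\infty$ and simple zeros at the ends of the $I_v$. At these zeros $dy$ is regular and nonzero. The finite poles of $dy$ are simple and lie at $\xi_a$, with residue $1$, and at $\xi'_a+i\pi d$, with residue $-1$.
\item Suppose that the two slanted sides of $\Delta$ are primitive. Then $\Sigma$ is the normalization of the mirror curve
\begin{equation}\label{eq:mirror}
\prod_a(1-e^{-\xi_a}X)-X^{j_*}Y^d\prod_a\bigl(1-(-1)^de^{-\xi'_a}X\bigr)+\sum_{v\ \mathrm{interior}}\tilde\kappa_vX^jY^k=0
\end{equation}
for some real $\tilde\kappa_v$ depending on $\nu$.
\end{enumerate}
\end{proposition}

The genus of $\Sigma$ is $|\cI|$. Concretely, cut the cylinder $\C/2\pi id\,\Z$ along all $I_v$ and their mirror images $\bar I_v$. Then glue each lip of $I_v$ to the opposite lip of $\bar I_v$ by the translation
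\[
u\mapsto u^\sigma=u-2\pi ik .
\]
Let $\fA_v$ run counterclockwise around $I_v$. Let $\fB_v$ run from a lip of $I_v$ through $D$ to the real axis, and then along the mirror path to $\bar I_v$.

The cycle $\fA_v$ is homotopic to a real oval, and $-\oint_{\fA_v}y\,du=2\pi\nu_v$ is the area that this oval encloses in the coordinates $(\log|X|,\log|Y|)$. All these ovals shrink as $\nu\to0$, so $\nu_v$ are the vanishing periods at a conifold point. Since $dH=-\pi^{-1}\Im(y\,du)$, the constant $T_v$ is the dual period $\frac1{2\pi i}\oint_{\fB_v}y\,du$, up to the terms that come from the branches of $y$.

\subsection{The recursion}

Let $B$ be the Bergman kernel of $\Sigma$ normalized on the cycles $\fA_v$. We recall~\cite[Definition~2.5]{ABDKS} in the present case $x=u$.

\begin{definition}\label{def:logtr}
The LogTR differentials of $(\Sigma,u,y,B)$ are determined by $\omega^{(0)}_1=-y\,du$, $\omega^{(0)}_2=B$, and the following conditions.
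\begin{enumerate}
\item At each zero of $du$, the expressions
\begin{gather*}
\omega^{(g)}_{n+1}(u,\mathbf u)+\omega^{(g)}_{n+1}(u^\sigma,\mathbf u),\\
\omega^{(g-1)}_{n+2}(u,u^\sigma,\mathbf u)+\sum_{\substack{g_1+g_2=g\\ \mathbf u_1\sqcup\mathbf u_2=\mathbf u}}\omega^{(g_1)}_{|\mathbf u_1|+1}(u,\mathbf u_1)\,\omega^{(g_2)}_{|\mathbf u_2|+1}(u^\sigma,\mathbf u_2),
\end{gather*}
divided by $du$ and $du^2$ respectively, are holomorphic in $u$. These are the linear and quadratic loop equations.
\item For $2g-2+n>0$ the $\fA$-periods of $\omega^{(g)}_n$ vanish, and its poles lie at the zeros of $du$, with one exception. At a finite pole $a$ of $dy$, with residue $1/\alpha$, the form $\omega^{(g)}_1$ has the principal part of
\begin{equation}\label{eq:vital}
-[\epsilon^{2g}]\Bigl(\frac1{\alpha\,\cS(\alpha\epsilon\partial_u)}\log(u-a)\Bigr)du .
\end{equation}
\end{enumerate}
\end{definition}

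The finite poles of $dy$ are called \emph{vital points}. Every polygon $\Delta$ as above gives at least one, so LogTR always differs here from the original recursion.

\subsection{The expansion of the traces}

\begin{theorem}\label{thm:main}
Let $\hbar\to\infty$, with $\nu=g_sN$ in a compact subset of $\R_{>0}^{\cI}$. Then for every $g_0\ge1$, uniformly in $\nu$,
\begin{equation}\label{eq:main}
\log Z(N,\hbar)=|\cI|\Bigl(\zeta'(-1)+\frac{\log g_s}{12}\Bigr)+\sum_{g=0}^{g_0}g_s^{2g-2}F_g(\nu)+O(g_s^{2g_0}).
\end{equation}
The functions $F_g$ are real analytic on $\R_{>0}^{\cI}$. They are determined by the periods of LogTR,
\begin{equation}\label{eq:periods}
\frac{\partial F_0}{\partial\nu_v}=-2\pi T_v,\qquad
\frac{\partial F_g}{\partial\nu_v}=i^{2g-1}\oint_{\fB_v}\omega^{(g)}_1\quad(g\ge1),
\end{equation}
and by the gap condition: the functions
\begin{equation}\label{eq:gap}
F_0,\qquad F_1+\frac1{12}\sum_v\log\nu_v,\qquad F_g-\frac{\mathrm B_{2g}}{2g(2g-2)}\sum_v\nu_v^{2-2g}\quad(g\ge2)
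\end{equation}
tend to zero as $\nu\to0$ along any ray.
\end{theorem}

\begin{remark}
The proof also identifies all the differentials $\omega^{(g)}_n$. They are the coefficients in the expansion of the cumulants of a current; see Proposition~\ref{prop:corr}.
\end{remark}

\begin{remark}\label{rem:scope}
Operators with monomials on three or more rows in every frame, such as that of local $\mathbb F_1$, are not covered. We also do not compare the additive constants fixed by~\eqref{eq:gap} with the normalization at large radius proposed in~\cite{GHM}.
\end{remark}

\section{The topological string and examples}\label{sec:appl}

\subsection{Change of framing}

The remodeling theorem is stated for the original recursion in a generic framing. The next statement removes the difference.

\begin{corollary}\label{cor:framing}
Let $f\ne0$ be real, with at most two values excluded. Let $\omega^{(g),f}_n$ be the differentials of the original topological recursion on $(\Sigma,u+fy,y,B)$. Then~\eqref{eq:periods} holds with $\omega^{(g),f}_1$ in place of $\omega^{(g)}_1$.
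\end{corollary}

\begin{proof}
We use~\cite[Theorem~2.8]{ABDKS}. Its hypothesis is that $dx$ and $dy$ are meromorphic, have simple and disjoint zeros, and that each is regular at the zeros of the other. Let $\omega^{\vee,(g)}_n$ be the LogTR differentials of the swapped pair $(y,x)$. For $n=1$ and $g\ge1$ the theorem gives a finite sum
\[
\omega^{\vee,(g)}_1=-\omega^{(g)}_1-\sum_{r\ge1}(\partial_y^r\phi_r)\,dy
\]
with meromorphic functions $\phi_r$. Here $-\omega^{(g)}_1$ is the term of the swap formula that contains no derivative in $y$. So $\omega^{(g)}_1+\omega^{\vee,(g)}_1$ is exact.

We check the hypothesis for $x=u+fy$, including $f=0$. By Proposition~\ref{prop:curve}(3), the meromorphic function $y'=dy/du$ takes values in $\R\cup\{\infty\}$ only on $\partial D$. By Hopf's lemma it is unramified there. Exclude the values of $f$ for which $1+fy'$ vanishes at $s=\pm\infty$. Then the zeros of $dy=y'du$ and of $dx=(1+fy')du$ are simple and disjoint, and neither form has a pole at a zero of the other. For $f\ne0$ every pole of $dy$ is a pole of $dx$. So there are no vital points, and LogTR is the original recursion.

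The stable dual differentials do not depend on $f$. Indeed, adding $fy$ to the second function of the pair $(y,u)$ changes neither the recursion kernel nor the dual vital points and their residues. Hence $\omega^{(g),f}_1-\omega^{(g)}_1$ is exact.
\end{proof}

By the variational formula of~\cite[Section~5]{EO07}, the periods in the corollary are the derivatives of the Eynard--Orantin free energies along the filling fractions. For the curve~\eqref{eq:mirror}, the remodeling theorem identifies these free energies with the Gromov--Witten potentials when $B$ is normalized on the large radius cycles~\cite{EO15,FLZ}. Normalizing $B$ on the vanishing cycles instead is the passage to the conifold frame~\cite{ABK,EMO}. So the $F_g$ in~\eqref{eq:main} are the conifold frame free energies, up to constants independent of $\nu$, as the conjecture predicts.

\subsection{Local $\mathbb P^2$}

Take $P_0=1+e^x$, $d=3$, $P_3=e^{2x}$ and $\cI=\{(1,1)\}$. Then $Z(N,\hbar)=\operatorname{Tr}\wedge^N\rho$, where
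\[
\rho^{-1}=e^{\hat x}+e^{\hat p}+e^{-\hat x-\hat p},\qquad[\hat x,\hat p]=i\hbar .
\]
The oval is $e^x+e^p+e^{-x-p}=-\tilde\kappa$. As $\nu$ runs over $(0,\infty)$, the parameter $-\tilde\kappa$ runs from the conifold value $3$ to large radius. Formula~\eqref{eq:Z0} below gives
\[
F_0=\frac{\nu^2}2\Bigl(\log\frac\nu{9\sqrt3}-\frac32\Bigr)-6\,\nu\Im\operatorname{Li}_2(e^{i\pi/3})+O(\nu^3),
\]
in agreement with~\cite{MZ}, where the parameter is $\lambda=\nu/4\pi^2$.

\subsection{Other geometries}

The three-term operator $e^{\hat x}+e^{\hat p}+e^{-m\hat x-n\hat p}$, with positive integers $m$ and $n$, corresponds to $p=1$, $p'=0$ and $d=m+n+1$. Any set of interior points can be used. For $m=n=2$, the two interior points give the genus two curve of $\C^3/\Z_5$ studied in~\cite{CGM}.

For $p=p'=j_*=1$ the interior points are $(1,k)$ with $0<k<d$. This is the geometry $Y^{d,0}$ of~\cite{BGT}, whose mirror curve has genus $d-1$. The case $d=2$ is local $\mathbb P^1\times\mathbb P^1$ with an arbitrary mass, treated in~\cite{KMZ}.

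\section{The Coulomb gas and its spectral curve}\label{sec:gas}

\subsection{The traces as a Coulomb gas}

Put
\begin{equation}\label{eq:VL}
V_\Lambda(u)=\int_\R V\Bigl(u+\frac\tau\Lambda\Bigr)\frac{d\tau}{4\cosh^2(\tau/2)} .
\end{equation}
The moments of this logistic density are generated by $\pi a/\sin\pi a=1/\cS(2\pi ia)$. The restriction of $V$ to an interior line $\R+i\pi k$ extends holomorphically to $|\Im s|<\pi$, with bounded derivatives on smaller strips. So Taylor's formula gives the asymptotic expansion
\begin{equation}\label{eq:VLexp}
V_\Lambda\sim\frac1{\cS(\epsilon\partial_s)}V
\end{equation}
uniformly near each such line. This is the source of~\eqref{eq:vital}.

\begin{lemma}\label{lem:gas}
The operators $A_v$ are of trace class. With $r_v=2d\sin(\pi k/d)$,
\begin{equation}\label{eq:gas}
Z(N,\hbar)=\prod_v\frac{(2\pi r_v)^{-N_v}}{N_v!}\int\exp\Bigl(-\sum_{a\ne b}G(u_a,u_b)-\Lambda\sum_a\bigl(V_\Lambda(u_a)-j_as_a\bigr)\Bigr)\prod_ads_a .
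\end{equation}
Here there are $N_v$ particles of species $v=(j,k)$. They move on $\R+i\pi k$ and have $j_a=j$.
\end{lemma}

\begin{proof}
Put $u=x/\Lambda$, so that the strip of $\cH$ becomes $\Pi$. The logistic average of $(a+\tau)_+$ is $\log(1+e^a)$. Hence $\Lambda V_\Lambda$ is harmonic with boundary values $\log P_0(\Lambda s)$ and $\log P_d(\Lambda s)$.

Choose a holomorphic $f$ with $|f|^2=e^{\Lambda V_\Lambda}$. Since $\log|f|=O(1+|s|)$, the Phragm\'en--Lindel\"of principle shows that multiplication by $f$ identifies $\cH$ with the Hardy space of $\Pi$. By Fourier transform, the reproducing kernel of the Hardy space is
\[
S(u,u')=\frac i{4\pi d\,\sinh((u-\bar u')/2d)} .
\]
It equals $1/2\pi r_v$ on the diagonal of $\R+i\pi k$. The operator $A_v$ becomes the Toeplitz operator of the measure $e^{\Lambda(js-V_\Lambda)}ds$ on this line. The measure is finite, so $A_v$ is of trace class. Now expand the Fredholm determinant and use Cauchy's identity
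\[
\det S(u_a,u_b)=\prod_aS(u_a,u_a)\prod_{a\ne b}e^{-G(u_a,u_b)}.\qedhere
\]
\end{proof}

\subsection{The equilibrium measure}

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
We use standard facts on Green potentials; see~\cite{ST,AG}. A minimizer exists because $G\ge0$ is lower semicontinuous and $V-js$ is confining. It satisfies the Frostman conditions
\[
H\ge js+T_v\ \text{ quasi-everywhere on }\R+i\pi k,\qquad H\le js+T_v\ \text{ on }\supp\mu_v .
\]
So $\mu$ has compact support and bounded potential. It is unique because $G$ is positive definite.

\emph{Convexity.} For a function or a measure, let the superscript $\eta$ denote the average of its translates by $\pm\eta\in\R$. The obstacles $js+T_v$ are affine, so $H\le H^\eta$ holds $\mu$-almost everywhere. That is,
\[
2G\mu\le2G\mu^\eta+(V^\eta-V)\qquad\mu\text{-almost everywhere}.
\]
The right side is superharmonic and nonnegative. By the domination principle the inequality holds everywhere. Thus $H$ is convex in $s$. By the continuity principle it is continuous.

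The harmonic function $H_{ss}\ge0$ on $\Pi\setminus\supp\mu$ is not identically zero, because $H_s$ has different limits at $\pm\infty$. So it is positive. The zero set $I_v$ of the convex function $E_v\ge0$ is a segment containing $\supp\mu_v$. Two of these segments share at most an endpoint. Since $H_{ss}=0$ along $I_v$, we get $I_v=\supp\mu_v$. This proves (2) and the uniqueness of the components $\mu_v$. It also proves (3), because $\Im y=-\pi H_s$.

\emph{The lips.} By reflection, $y$ extends across each lip of $I_v$, with $\Im y=-\pi j$ there. The density of $\mu_v$ is $(y_+-y_-)/4\pi^2$, where $y_\pm$ are the values on the upper and lower lips. By (3) and Hopf's lemma, $y_+''<0<y_-''$. So the density is strictly concave, and hence positive inside $I_v$.

Suppose that two segments with slopes $j<j'$ share an endpoint $e$. Then $H$ has a corner at $e$. So $y=(j'-j)\log(u-e)+O(1)$ above the line, and $y=-(j'-j)\log(u-e)+O(1)$ below it. The density would tend to $-\infty$. Hence the segments are disjoint.

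\emph{The endpoints.} Let $e$ be the left end of $I_v$ and put $z=\sqrt{u-e}$, with $\Im z>0$. By reflection in $z$,
\begin{equation}\label{eq:tip}
H-js-T_v=\Im\sum_{n\ge1}c_nz^n,\qquad c_n\in\R .
\end{equation}
The convex function $E_v$ is locally Lipschitz, so $c_1=0$. Therefore $y$ is holomorphic in $z$, and
\[
dy/du=a_{-1}z^{-1}+a_0+a_1z+\cdots
\]
with real coefficients. If $a_{-1}=0$, then (3) forces $a_1<0$. In that case $y_+-y_-=\frac43a_1z^3+\cdots$ is negative for small $z>0$, which is impossible. So $dy/dz\ne0$ at $e$. The right end is treated in the same way, and (1) follows.

\emph{The outer boundary.} On the two boundary lines, $\Im y$ is piecewise constant with values in $\pi\Z$. At the corners we have $y=\log(u-\xi_a)+O(1)$ and $y=-\log(u-\xi'_a-i\pi d)+O(1)$. Near $s=-\infty$, the function $H-j_*s\Im u/\pi d$ is bounded and vanishes on the boundary. By reflection it is harmonic in the coordinate $e^{u/d}$. So $y+j_*u/d$ is holomorphic in this coordinate and vanishes at its origin. The other end is similar. Since $X$ and $Y$ are real on $\partial D$, they extend to $\Sigma$, and (4) follows.

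The orders of $X$ and $Y$ at their zeros and poles give the side vectors of $\Delta$. The map $(X,Y)$ is birational onto its image, because a vital point is the only preimage of its image and is unramified. So the image has Newton polygon $\Delta$. The values of $X$ at the vital points are the roots of the bottom and top rows of its equation. The ratio of the two rows is fixed by $X^{j_*}Y^d\to1$ at $s=-\infty$. This gives (5).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first prove that the gas has an asymptotic expansion, uniformly along a path that shrinks the slits to points. We then identify the cumulants with LogTR and integrate along the path.

\subsection{A path to the Gaussian model}

Let $T_v^0$ be the minimum of $V-js$ on $\R+i\pi k$, attained at $u_v$, and put $c_v=V_{ss}(u_v)>0$. The points $u_v$ are distinct. Take a parameter $\theta=(\delta,t)\in[0,1]\times\R_{>0}^{\cI}$ and a large $M$ such that the numbers $N_v=Mt_v$ are integers. For $\delta>0$ put
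\[
\Lambda=M/\delta^2,\qquad u=u_v+\delta w .
\]
Then $\nu=2\pi\delta^2t$. The theorem concerns $\delta=1$, and letting $\delta\to0$ means letting $\hbar\to\infty$ at fixed $N$.

Each species gets its own copy of the $w$-line. Let $L$ be the sum of unit masses at the particles. On the copy of $v$ put
\[
U_M(w)=\delta^{-2}\bigl(V_\Lambda(u)-js-T_v^0\bigr).
\]
Put $K(w,w')=G(u,u')+\log(|u-u'|/r_v)$ within one species, and $K(w,w')=G(u,u')-G(u_v,u_{v'})$ for two different species. Then~\eqref{eq:gas} reads $Z=Z_0\,\cZ(\delta)/\cZ(0)$, where
\begin{gather}
\cZ(\delta)=\int\prod_v\prod_{a<b}(w_{v,a}-w_{v,b})^2\;e^{-ML(U_M)-K(L,L)}\,dw,\notag\\
Z_0=\prod_v\frac{\prod_{n<N_v}n!}{(2\pi)^{N_v/2}}\;\frac{e^{-\Lambda N_vT_v^0}}{(\Lambda c_vr_v^2)^{N_v^2/2}}\;\prod_{v\ne v'}e^{-N_vN_{v'}G(u_v,u_{v'})}.\label{eq:Z0}
\end{gather}
By~\eqref{eq:VLexp}, $U_M$ has an expansion in $M^{-2}$, which can be differentiated in $\delta$. Denote its leading term by $U$. The coefficients of this expansion, and the kernel $K$, are analytic in $\delta$ up to $\delta=0$. At $\delta=0$ we have $U_M=c_vw^2/2$ and $K=0$.

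Let $\tilde\mu$ be the equilibrium measure in the variable $w$, scaled to have masses $t_v$. At $\delta=0$ it consists of semicircle laws. For a function $\varphi$ on the disjoint union of the lines put
\begin{gather*}
\varphi^\sharp(w,w')=\delta_{vv'}\frac{\varphi(w)-\varphi(w')}{w-w'}-\varphi(w)\,\partial_wK-\varphi(w')\,\partial_{w'}K,\\
\cD\varphi(w)=2\int\varphi^\sharp(w,w')\,d\tilde\mu(w')-\varphi(w)U'(w).
\end{gather*}
Let $\mathcal O$ be the Banach space of bounded holomorphic functions on a union of thin ellipses, one around each segment of $\supp\tilde\mu$.

\begin{lemma}\label{lem:invert}
The operator $\cD$ is an isomorphism from $\mathcal O$ onto the quotient of $\mathcal O$ by the locally constant functions. The measure $\tilde\mu$ depends analytically on $\theta$, including at $\delta=0$.
\end{lemma}

\begin{proof}
On the support, the Euler--Lagrange equation gives
\begin{equation}\label{eq:D}
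\cD\varphi(w)=-2\,\mathrm{p.v.}\!\int\frac{\varphi(w')\,d\tilde\mu_v(w')}{w-w'}-2\int\varphi(w')\,\partial_{w'}K\,d\tilde\mu(w').
\end{equation}
The density is a square root times a function without zeros in the ellipse. So the first term is an isomorphism by Tricomi's formula. Its inverse is a divided difference integrated against the arcsine law, which is bounded on $\mathcal O$. The second term is compact, since $K$ is holomorphic on a larger domain.

It remains to prove injectivity. For $\delta=0$ this is clear. For $\delta>0$, integration by parts shows that~\eqref{eq:D} is twice the Green potential of the measure $\varsigma=(\varphi\tilde\mu)'$, which has mass zero on each segment. If this potential is locally constant, then $G(\varsigma,\bar\varsigma)=0$, and so $\varphi=0$.

For $\theta$ near $\theta_0$, look for the equilibrium measure as the image of $\tilde\mu_{\theta_0}$ under $w\mapsto w+\varphi(w)$, with the masses rescaled. The equality in the Frostman conditions is then an analytic equation for $\varphi\in\mathcal O$, with linearization $-\cD$. The implicit function theorem gives an analytic family of solutions.

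We must check that they also satisfy the inequality $E_v\ge0$. Near the endpoints it follows from the square root behaviour of the density. On bounded sets away from the support it follows by continuity. For large $|w|$ we have
\[
\delta^{-2}E_v\ge U(w)-2t_v\log(2+|w|)-C,
\]
because $G\ge0$ and $G(u,u')\ge-\log|u-u'|-C$. The right side is positive for large $|w|$, uniformly in $\theta$, since $U$ is convex and has its minimum at $w=0$. The Frostman conditions characterize the minimizer, which finishes the proof.
\end{proof}

\subsection{Existence of the expansion}

Fix $\theta_0$. Choose compact intervals $J_v$ that contain the segments of $\supp\tilde\mu_{\theta_0}$ in their interiors and are close to them. The estimates below are uniform for $\theta$ near $\theta_0$, and by compactness they extend to compact sets of parameters. Put $\ell=L-M\tilde\mu$, which is $L-\Lambda\mu$ in the variable $u$. It has mass zero for each species.

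\begin{lemma}\label{lem:conc}
With probability $1-O(e^{-cM})$, all particles of each species $v$ lie in $J_v$, and $|\ell(f)|\le CM^{2/3}\|f\|_{C^1}$ for all $f\in C^1(\bigsqcup J_v)$. Moreover, for $\delta>0$,
\[
\log Z=-\Lambda^2\cE(\mu)+O(M\log M).
\]
\end{lemma}

\begin{proof}
For $\delta=0$ the first statement is classical, so let $\delta>0$. Write $|N|=\sum N_v$. By Lemma~\ref{lem:invert}, the density of $\tilde\mu$ is bounded. By the same lemma and convexity, $\Lambda E_v\ge cM(1+|w|)$ outside $J_v$.

The exponent in~\eqref{eq:gas} equals
\[
-\Lambda^2\cE(\mu)-Q-\Lambda\sum_aE_{v_a}(u_a)+O(M),
\]
where
\[
Q=\sum_{a\ne b}G(u_a,u_b)-2\Lambda G(L,\mu)+\Lambda^2G(\mu,\mu).
\]
Let $\hat\mu_v$ be $\mu_v$ normalized to mass one, and apply Jensen's inequality with the product of these measures. The mean of $Q$ is $|N|\log\delta+O(M)$, and so is the entropy. Hence the integral in~\eqref{eq:gas} is at least $e^{-\Lambda^2\cE(\mu)-CM}$.

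For the upper bound, spread each particle over a circle of radius $\delta M^{-2}$ in the $u$-plane. Let $\ell^\flat$ be the resulting version of $\ell$. Since $G$ is superharmonic,
\[
Q\ge G(\ell^\flat,\ell^\flat)-|N|\log(M^2/\delta)-CM .
\]
Also $\int e^{-\Lambda E_v}ds\le C\delta$, so the powers of $\delta$ cancel. This gives the estimate of $\log Z$. It also shows that
\begin{equation}\label{eq:good}
G(\ell^\flat,\ell^\flat)\le M^{4/3}
\end{equation}
with probability $1-O(e^{-M})$.

Now single out one particle of species $v$, and let $L'$ be the sum of the other masses. Assume that~\eqref{eq:good} holds for some position of the chosen particle. Its conditional density in $w$ is proportional to $e^{-\Phi}$, where $\Phi=\Lambda(V_\Lambda-js)+2GL'$. By Jensen's inequality this density is at most $C\exp(\hat\mu_v(\Phi)-\Phi(u))$.

Let $\varsigma$ be the uniform probability measure on the circle of radius $\eta\delta$ about $u$, with $\eta$ small and fixed. Superharmonicity and the bound on the density of $\tilde\mu$ give
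\[
\Phi(u)-\hat\mu_v(\Phi)\ge\Lambda E_v(u)+2G(\varsigma-\hat\mu_v,\,L'-\Lambda\mu)-C\eta M-C .
\]
The energy of $\varsigma-\hat\mu_v$ and the supremum of its potential are both $O(\log((2+|w|)/\eta))$. The potential is Lipschitz on the scale of $w$, with constant $O(1/\eta)$. So we may replace $L'-\Lambda\mu$ by $\ell^\flat$, and the Cauchy--Schwarz inequality bounds the middle term by $CM^{2/3}\log((2+|w|)/\eta)$. For small $\eta$ the conditional density outside $J_v$ is therefore at most $e^{-cM(1+|w|)}$. This confines all the particles.

Finally, extend $f$ to a function supported near $\bigsqcup J_v$ in the plane. Its Dirichlet norm is at most $C\|f\|_{C^1}$, and this norm is invariant under scaling. So~\eqref{eq:good} gives the bound on $\ell(f)$.
\end{proof}

From now on $\E$ refers to the gas restricted to the intervals $J_v$. The restriction changes $\cZ(\delta)$ by a factor $1+O(e^{-cM})$.

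\begin{lemma}\label{lem:exp}
Let $f$ be holomorphic near $(\supp\tilde\mu)^n$, and let the $J_v$ be close enough to the support. Then $\E\,\ell^{\otimes n}(f)$ has an asymptotic expansion in nonnegative powers of $1/M$. The coefficients are analytic in $\theta$. The expansion is uniform in $\theta$ and for $f$ in bounded sets.
\end{lemma}

\begin{proof}
Integrate by parts along the vector field $\sum_a\varphi(w_a)\partial_{w_a}$, cut off near the ends of the $J_v$. By Lemma~\ref{lem:conc}, applied to smaller intervals, the cutoff gives an exponentially small error. For $F=\prod_{b=2}^n\ell(f_b)$ and $F_b=F/\ell(f_b)$ we obtain
\begin{equation}\label{eq:DS}
\E\Bigl[F\cdot\bigl(\varphi^\sharp(L,L)-ML(\varphi U_M')\bigr)+\sum_bL(\varphi f_b')F_b\Bigr]=O(e^{-cM}).
\end{equation}
Substitute $L=M\tilde\mu+\ell$ and $\varphi=\cD^{-1}f_1$. The term of order $M^2$ vanishes by the Euler--Lagrange equation, and $\ell$ annihilates locally constant functions. Thus
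\[
\E[\ell(f_1)F]=\E\Bigl[-\frac{\varphi^\sharp(\ell,\ell)}M\,F-\sum_b\frac{L(\varphi f_b')}M\,F_b+L\bigl(\varphi\,(U_M-U)'\bigr)F\Bigr]+O(e^{-cM}).
\]
By Cauchy's formula this extends from products to all holomorphic $f$, on slightly smaller ellipses.

Say that $M^{-q}$ times a moment of order $n$ has type $(q,n)$. By Lemma~\ref{lem:conc}, such a term is $O(M^{2n/3-q})$. Since $U_M-U$ has an expansion starting at $M^{-2}$, the identity replaces a term of type $(q,n)$ by terms of types
\[
(q+1,n+1),\qquad(q,n-2),\qquad(q+1,n-1),\qquad(q+2,n),
\]
and by terms with larger $q$. In each case $2n/3-q$ drops by at least $1/3$. After finitely many steps, every term either has $n=0$ or is smaller than a prescribed power of $1/M$. The terms with $n=0$ are built from $\tilde\mu$, $\cD^{-1}$, $K$ and the coefficients of $U_M$. So they are analytic in $\theta$.
\end{proof}

\subsection{Emergence of logarithmic topological recursion}

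In this subsection $\delta>0$, and we use the variable $u$ on the cylinder $\C/2\pi id\,\Z$. Put
\begin{gather*}
r(u,u')=2\partial_uG=\frac1{2d}\Bigl(\coth\frac{u-\bar u'}{2d}-\coth\frac{u-u'}{2d}\Bigr),\\
B_0(u,u')=\frac{du\,du'}{4d^2\sinh^2((u-u')/2d)} .
\end{gather*}
Let $y_\Lambda=-2\pi i\,\partial_uV_\Lambda$ in $\Pi$, and $y_\Lambda(u)=\overline{y_\Lambda(\bar u)}$ in the mirror strip. Define the \emph{current}
\[
\sJ(u)=\Bigl(-\frac{y_\Lambda(u)}\epsilon+\sum_ar(u,u_a)\Bigr)du .
\]
Let $\omega_n$ be the asymptotic expansion of the $n$-th cumulant of $\sJ$, plus $B_0$ if $n=2$. By Lemma~\ref{lem:exp} it is a series in $\epsilon$. Only nonnegative powers occur, apart from the term $-y\,du/\epsilon$ of $\omega_1$.

\begin{proposition}\label{prop:corr}
We have $\omega_n=\sum_{g\ge0}\epsilon^{2g-2+n}\omega^{(g)}_n$, where $\omega^{(g)}_n$ are the LogTR differentials of Definition~\ref{def:logtr}.
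\end{proposition}

\begin{proof}
\emph{Poles and periods.} The forms $r(u,u_a)du$ and $B_0$ are holomorphic at $s=\pm\infty$. By~\eqref{eq:VLexp}, the expansion of $y_\Lambda$ is $\cS(\epsilon\partial_u)^{-1}$ applied to $-2\pi i\,\partial_uV$. Its terms of positive order, multiplied by $du$, are meromorphic on the cylinder and holomorphic at $s=\pm\infty$. Their only poles are the vital points. There they give $\omega_1$ the principal parts~\eqref{eq:vital}, with $\alpha=\pm1$.

So the coefficient of $\epsilon^q$ in $\omega_n$, for $q\ge0$, is holomorphic on the cut cylinder, except for these poles and the pole of $B_0$. Its $\fA$-periods vanish, because $\oint_{\fA_v}\sJ=-2\pi iN_v$ is not random.

\emph{Loop equations.} Let $u$ be near $I_v$. The continuation of $y$ through the slit is
\[
y^\sigma(u)=\overline{y(\overline{u^\sigma})}-2\pi ij .
\]
Accordingly we add $\Lambda j\,du$ to $\sJ(u^\sigma)$. In the sum $\sJ(u)+\sJ(u^\sigma)$ the poles at the particles cancel, so it is holomorphic near $I_v$. This is the linear loop equation.

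For the difference, note that $2\partial_sG(u,u')=r(u,u')-r(u^\sigma,u')$ on the line of $v$. Let $W(u)=\sum1/(u-u_a)$, summed over the species $v$. Then
\[
\bigl(\sJ(u)-\sJ(u^\sigma)\bigr)/du=-2W(u)+R(u),
\]
where $R$ is holomorphic near $I_v$. The derivative of the exponent in~\eqref{eq:gas} with respect to $s_a$ is
\[
\sum_{b\ne a}\frac2{u_a-u_b}-R(u_a),
\]
where $b$ runs over the species $v$. Here we used that the term $b=a$ of $R$ vanishes at $u_a$.

Integration by parts with the vector field $\sum_a(u-u_a)^{-1}\partial_{s_a}$ shows that $\E[W^2-RW]$ is holomorphic near $I_v$, up to an exponentially small error. So the same is true of $\E(R-2W)^2$, and hence of $\E[\sJ(u)\sJ(u^\sigma)]$.

Now multiply the weight by $\exp\sum_b\tau_b\sum_ar(u'_b,u_a)$, with formal parameters $\tau_b$ and points $u'_b$ away from the slits. Along the line of $v$,
\[
\partial_sr(u',u)\,du\,du'=B_0(u^\sigma,u')-B_0(u,u').
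\]
So the same computation applies with $\sJ(u)$ replaced by $\sJ(u)+\sum_b\tau_bB_0(u,u'_b)/du'_b$. Differentiate in the $\tau_b$, and note that $B_0(u,u^\sigma)/du^2$ is constant. We find that
\begin{equation}\label{eq:QLE}
\omega_{n+2}(u,u^\sigma,\mathbf u)+\sum_{\mathbf u_1\sqcup\mathbf u_2=\mathbf u}\omega_{|\mathbf u_1|+1}(u,\mathbf u_1)\,\omega_{|\mathbf u_2|+1}(u^\sigma,\mathbf u_2)
\end{equation}
is holomorphic in $u$ near $I_v$, order by order in $\epsilon$.

\emph{Uniqueness.} The LogTR series satisfy the same two equations near all of $I_v$. Indeed, both expressions are invariant under $\sigma$ and could have poles only at the ends of $I_v$, where they are regular by definition.

Suppose that the two systems agree in all orders below $\epsilon^q$, for all $n$, where $q\ge0$. Fix all arguments but the first, and let $\chi(u)\,du$ be the difference of the coefficients of $\epsilon^q$ in $\omega_n$. It is holomorphic on the cut cylinder and has zero $\fA$-periods. By the linear equation and the coefficient of $\epsilon^{q-1}$ in~\eqref{eq:QLE}, the functions
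\[
\chi(u)+\chi(u^\sigma),\qquad(y-y^\sigma)\bigl(\chi(u)-\chi(u^\sigma)\bigr)
\]
are holomorphic near $I_v$. By Proposition~\ref{prop:curve}(1), $y-y^\sigma$ is a square root times a function without zeros near $I_v$. So $\chi\,du$ glues to a holomorphic differential on $\Sigma$. Its $\fA$-periods vanish, so $\chi=0$.
\end{proof}

We now regard the $N_v=\nu_v/g_s$ as continuous variables in these formal series.

\begin{lemma}\label{lem:var}
At fixed $u$ and $\Lambda$ we have $\partial_{N_v}\omega_n=\oint_{\fB_v}\omega_{n+1}$, where the integral is taken in the last argument.
\end{lemma}

\begin{proof}
This is the argument of~\cite[Section~5]{EO07}, with the vital points added. Differentiating the loop equations in $N_v$ gives a linear system. Integrating the loop equations with one more argument over $\fB_v$ gives the same system.

Both sides of the claimed identity are holomorphic on the cut cylinder. On the left this uses that the singularities at the vital points and at $s=\pm\infty$ do not depend on $\nu$. Their $\fA$-periods vanish, except that for $n=1$ both have the period $-2\pi i$ over $\fA_v$. The uniqueness argument above shows that they agree.
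\end{proof}

\subsection{The free energy}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: the expansion.} For the restricted gas,
\[
\partial_\delta\log\cZ(\delta)=-\E\bigl[ML(\partial_\delta U_M)+(\partial_\delta K)(L,L)\bigr].
\]
Cover $[0,1]$ by finitely many intervals on which the $J_v$ can be kept fixed, and integrate the expansion of Lemma~\ref{lem:exp}. This gives
\begin{equation}\label{eq:fq}
\log(Z/Z_0)\sim\sum_{q\ge0}M^{2-q}f_q(\delta,t),
\end{equation}
with $f_q$ analytic and $f_q(0,t)=0$. The left side depends only on $N$ and $\Lambda$, so
\[
f_q(1,\delta^2t)=\delta^{4-2q}f_q(\delta,t).
\]
We also have Barnes' expansion
\[
\log\frac{\prod_{n<N}n!}{(2\pi)^{N/2}}\sim\frac{N^2}2\Bigl(\log N-\frac32\Bigr)-\frac{\log N}{12}+\zeta'(-1)+\sum_{g\ge2}\frac{\mathrm B_{2g}N^{2-2g}}{2g(2g-2)} .
\]
Together with~\eqref{eq:Z0}, these formulas give an expansion $\fF$ of $\log Z$. It has the form~\eqref{eq:main}, except that odd powers of $g_s$ are not yet excluded.

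By Lemma~\ref{lem:conc}, $F_0=-4\pi^2\min\cE$. The constants $T_v$ are the Lagrange multipliers of the masses $\nu_v/2\pi$. This proves the first formula in~\eqref{eq:periods}.

\emph{Step 2: the gap.} Every $\delta$-derivative of $\log\cZ$ is a polynomial in moments of $\ell$, and so has a uniform expansion. Hence~\eqref{eq:fq} may be differentiated any number of times.

The Taylor series of $\log(Z/Z_0)$ at $\delta=0$ is the perturbation series of a Gaussian model in $\Lambda^{-1}=\delta^2/M$. By Wick's theorem its coefficients are polynomials in the $N_v$, and they vanish at $N=0$. A monomial of degree $m\ge1$ in the coefficient of $\Lambda^{-n}$ contributes to $f_q$ when $2-q=m-n$. Then $n\ge q-1$. So $f_q(\delta,t)=O(\delta^{2q-2})$ for $q\ge1$, and $f_q(1,\delta^2t)=O(\delta^2)$ for all $q$. This proves~\eqref{eq:gap}.

\emph{Step 3: parity.} Write $\langle\cdot\rangle$ and $\langle\cdot\,;\cdot\rangle$ for the expansions of means and covariances. Let $\partial_\Lambda$ be taken at fixed $N$, and put $\phi=\partial_\Lambda(\Lambda V_\Lambda)-js$ on the line of $v$. Differentiation of~\eqref{eq:gas} gives
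\begin{equation}\label{eq:ray}
\partial_\Lambda\fF=-\langle L(\phi)\rangle=\frac1{2\pi i}\sum_{v'}\oint_{\fA_{v'}}\phi\,\omega_1 .
\end{equation}
The series $\phi$ is even in $\epsilon$, and $\omega_1$ is odd by Proposition~\ref{prop:corr}. So for odd $q$ the term $M^{2-q}f_q$ is annihilated by $\partial_\Lambda$. It is then independent of $\delta$, and hence zero.

\emph{Step 4: the periods.} Put
\[
\fP_v=-\Lambda T_v+\sum_{g\ge1}\epsilon^{2g-1}\oint_{\fB_v}\omega^{(g)}_1 .
\]
Formulas~\eqref{eq:periods} say that $\partial_{N_v}\fF=\fP_v$. We first show that the two sides have the same derivative $\partial_\Lambda$.

Let $u$ lie on the line of $v$, just outside an end $e$ of $I_v$. Then $\bar u=u^\sigma$. Call a Laurent series \emph{odd} if it contains only odd powers of $\sqrt{u-e}$. For a meromorphic differential without residue at $e$, the integral from $u$ to $\bar u$ through the real axis equals its $\fB_v$-period plus an odd series. Consider
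\[
\Psi(u)=-\bigl\langle\Lambda(V_\Lambda(u)-js)+2GL(u)\bigr\rangle .
\]
Its leading term is $-\Lambda(T_v+E_v(u))$, and $E_v$ is odd by~\eqref{eq:tip}. The further terms are $\epsilon^{2g-1}\int_u^{\bar u}\omega^{(g)}_1$. This holds because $\int_u^{\bar u}r(\cdot,u')=-2G(u,u')$, and because the corrections in~\eqref{eq:VLexp} vanish on the real axis away from the corners. Hence
\[
\Psi=\fP_v+\text{odd}.
\]
Differentiating the mean gives
\[
\partial_\Lambda\Psi=-\phi(u)+\langle L(\phi);2GL(u)\rangle .
\]

On the other hand, by~\eqref{eq:ray} and Lemma~\ref{lem:var},
\[
\partial_{N_v}\partial_\Lambda\fF+\text{odd}=\frac1{2\pi i}\sum_{v'}\oint_{u'\in\fA_{v'}}\phi(u')\int_u^{\bar u}\omega_2(u',\cdot),
\]
where the contour $\fA_v$ encloses $u$. Shrink this contour past $u$. The inner integral has a simple pole at $u'=u$ with residue $-1$, which contributes $-\phi(u)$. The remaining contours give $\langle L(\phi);2GL(u)\rangle$. So the right side equals $\partial_\Lambda\Psi$. The derivative of an odd series is odd, and therefore
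\[
\partial_\Lambda(\partial_{N_v}\fF-\fP_v)=0 .
\]

Thus, for $g\ge1$, the coefficient of $M^{1-2g}$ in $\partial_{N_v}\fF-\fP_v$ does not depend on $\delta$. We compute it at $\delta=0$. For $\partial_{N_v}\fF$ only the Barnes term survives, and it gives $-\frac{\mathrm B_{2g}}{2g}N_v^{1-2g}$.

The corresponding coefficient $\Psi_g(w)$ of $\Psi$ is analytic in $\delta$ up to $\delta=0$, by Lemma~\ref{lem:exp}. Near the slit it is a constant plus a holomorphic function divided by
\[
\varrho=\bigl((w-w^-)(w-w^+)\bigr)^{m+1/2}.
\]
Here $w^\pm$ are the ends of the slit, and $m$ depends only on $g$. The constant is the coefficient of $\fP_v$. It equals $\oint\Psi_g\varrho\,dw/\oint\varrho\,dw$, so it is continuous in $\delta$.

At $\delta=0$ this constant is the period of $\omega^{(g)}_1$ for a single Gaussian ensemble, that is, for the Weber curve. That period is the derivative $-\frac{\mathrm B_{2g}}{2g}N_v^{1-2g}$ of the Gaussian free energy~\cite{EO07,IKT}. So the difference vanishes. This proves~\eqref{eq:periods} and the theorem.
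\end{proof}

\end{document}
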